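# Exact gyration-radius exponents for long-range directed animals below the upper-critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider directed lattice animals built from dimers on $\mathbb Z^d$, where a dimer of displacement $x$ has weight $D(x)\asymp|x|^{-d-\alpha}$. For $d=1$, $\frac13<\alpha<3$, and for $d=2$, $\frac23<\alpha<2$, we prove that an animal of size $n$ has gyration radius of order $n^{2/(d+\alpha)}$, for every moment $r\in(0,\alpha)$. The total weight of such animals is of order $\lambda_c^{2n}n^{-2d/(d+\alpha)}$. These exponents are not the mean-field ones, and no spread-out or other small parameter is needed. For $d=1$ and $\alpha>3$ we prove that the exponents take their short-range values. The crossover therefore occurs at $\alpha=3$, as Sak's criterion predicts, and not at $\alpha=2$. We also obtain the Yang–Lee edge exponent of the long-range monomer–dimer model.

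## 1. Introduction

### 1.1. Motivation

How large is a random polymer whose bonds can be very long? Let $D$ be a probability distribution on $\mathbb Z^d$ with $D(o)=0$, $D(x)=D(-x)$ and
$$D(x)\asymp|x|^{-d-\alpha}\qquad[x\ne o]\tag{1.1}$$
for some $\alpha>0$. Here $f\asymp g$ means that $f/g$ is bounded away from zero and infinity.

For sufficiently spread-out self-avoiding walk and oriented percolation in dimensions $d>2(\alpha\wedge2)$, Chen and Sakai [6] found the asymptotics of the gyration radius of every order $r\in(0,\alpha)$, and proposed that their method should extend to lattice trees. In that regime the interaction changes only constants, and the exponent changes form at $\alpha=2$, as it does for random walk.

Below the upper-critical dimension the interaction should change the exponents. Two questions then arise: what are the new exponents, and at which $\alpha$ do they cross over to those of the finite-range model? According to Fisher, Ma and Nickel [10] and Sak [19], the two-point exponent satisfies $2-\eta=\alpha$ until $\alpha$ reaches the finite-range value of $2-\eta$, which need not be 2. We answer both questions for a directed branched polymer.

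A *dimer* is a two-point set $\{x,y\}\subset\mathbb Z^d$, with weight $D(x-y)$. A *directed animal* rooted at $o$ is a finite, possibly empty, sequence $A=(A_1,\dots,A_T)$ of nonempty finite sets of dimers such that:

- $A_1$ consists of a single dimer, which contains $o$;
- the dimers in each layer $A_t$ are pairwise disjoint;
- every dimer in $A_{t+1}$ intersects some dimer in $A_t$.

For nearest-neighbor $D$ on $\mathbb Z$, this is Viennot's description of the usual directed animals on the triangular lattice [3, 21].

Let $|A|=\sum_t|A_t|$, and let $D(A)$ be the product of the weights of all dimers in $A$. Let $N_x(A)$ be the number of dimers in $A$ that contain $x$, plus one if $x$ is the root. We define
$$a_n=\sum_{|A|=n}D(A),\qquad\varphi_n(x)=\sum_{|A|=n}D(A)N_x(A),$$
so that $\sum_x\varphi_n(x)=(2n+1)a_n$. The gyration radius of order $r$ is
$$\xi_n^{(r)}=\bigg(\frac{\sum_x|x|^r\varphi_n(x)}{\sum_x\varphi_n(x)}\bigg)^{1/r}.$$
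Mean-field theory for branched polymers gives a correction $n^{-3/2}$ to the exponential growth of $a_n$, and a radius $n^{1/(2\alpha)}$ when $\alpha<2$.

### 1.2. Main results

As recalled in Section 2, $a_n=\int s^{2n}\rho(\mathrm ds)$ for a symmetric probability measure $\rho$, the limiting distribution of the zeros of the monomer–dimer partition function. Let $\lambda_c\in[1,2]$ be the top of its support. We define the susceptibility by
$$\chi(\delta)=\sum_{n=0}^\infty(\lambda_c+\delta)^{-2n-2}\sum_x\varphi_n(x)\qquad[\delta>0].$$

We distinguish three cases:

- **(LR)** $d=1$ and $\frac13<\alpha<3$, or $d=2$ and $\frac23<\alpha<2$;
- **(SR)** $d=1$ and $\alpha>3$;
- **(B)** $(d,\alpha)=(1,3)$ or $(2,2)$.

In all three cases we set
$$\nu=\frac2{d+(\alpha\wedge3)},\qquad\gamma=2-d\nu\in(\tfrac12,2).\tag{1.2}$$

**Theorem 1.1.** *Assume (1.1). In cases (LR) and (SR), for $\delta\in(0,1]$,*
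$$\chi(\delta)\asymp\delta^{-\gamma},\qquad\rho([\lambda_c-\delta,\lambda_c])\asymp\delta^{d\nu}.$$
*In case (B), the same holds up to powers of $\log(2/\delta)$.*

Thus, in case (LR), the Yang–Lee edge exponent, in its integrated form, is $\sigma=d\nu-1=(d-\alpha)/(d+\alpha)$. The next theorem is our main result.

**Theorem 1.2.** *Assume (1.1). In cases (LR) and (SR), for every $r\in(0,\alpha)$ and all $n\ge1$,*
$$a_n\asymp\lambda_c^{2n}\,n^{-d\nu},\qquad\xi_n^{(r)}\asymp n^\nu.$$
*In case (B), the same holds up to powers of $\log(n+1)$.*

The lower limit $\alpha=d/3$ in (LR) is where mean-field behavior ends.

**Theorem 1.3.** *Assume (1.1). If $d\ge3\alpha$, then $a_n=\lambda_c^{2n}n^{-3/2+o(1)}$.*

Together these results determine the counting exponent on $\mathbb Z$ for every $\alpha$.

**Corollary 1.4.** *For $d=1$, we have $a_n=\lambda_c^{2n}n^{-\theta+o(1)}$, where*
$$\theta=\begin{cases}3/2,&0<\alpha\le1/3,\\2/(1+\alpha),&1/3\le\alpha\le3,\\1/2,&\alpha\ge3.\end{cases}$$

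In particular, for $d=1$ and $2<\alpha<3$, the distribution $D$ has finite variance, but the polymer does not have the finite-range exponents.

The values of the exponents are those suggested by physics. Directed animals belong to the Yang–Lee universality class [5, 8], and Fisher's relation $\sigma=(d-2+\eta)/(d+2-\eta)$ [9] with $2-\eta=\alpha$ gives the formula above. The location of the crossover is still debated. For example, a recent perturbative study near six dimensions recovers the short-range exponents as $\alpha\to2$ [18].

Exact exponents for finite-range branched polymers come from solvable gases [4, 8], which are not available for (1.1). For long-range weakly self-avoiding walk, Slade [20] computed the susceptibility exponent to first order just below the upper-critical dimension.

The closest earlier work is Hutchcroft's theory of long-range percolation [17]. It gives the volume exponent $(d+\alpha)/(d-\alpha)$ in an effectively long-range regime that includes $d\le2$, $d/3<\alpha<1$, without locating the crossover. From that work we take the strategy of removing long bonds scale by scale and showing that mean-field scaling is unstable. Our implementation is spectral. To our knowledge, Theorem 1.2 is the first exact determination of a non-mean-field gyration exponent for a long-range polymer on $\mathbb Z^d$.

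The theorems concern directed animals only; we do not determine the exponents of self-avoiding walk or oriented percolation. Unlike [6], we do not identify amplitudes. The cases $d=2<\alpha$ and $3\le d<3\alpha$ remain open.

### 1.3. Outline and notation

The two-point function is a sum of squared resolvent entries of an operator on the tree of self-avoiding paths. We use this in three steps.

1. Adding a few long bonds changes $\rho$ approximately by a free convolution with a semicircle law. Wherever $\chi(\delta)$ exceeds $\delta^{-2\alpha/(d+\alpha)}$ by a large factor, this forces it to vary no faster than $\delta^{-1/2}$. The upper bound on $\chi$ follows.
2. Suppose that bonds of a given length are rare along paths at distance $\Delta$ from criticality. We show that at distance $\delta<\Delta$ a path contains only $O(\sqrt{\Delta/\delta})$ of them. Summing over lengths bounds the radius, and produces the threshold $d+\alpha=4$.
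3. Since the zeros of the partition function are real, a large animal cannot fit in a small box. This turns the two upper bounds into matching lower bounds.

Throughout, $c$ and $C$ are positive finite constants that may depend on $D$ and $r$. The norm $\|\cdot\|$ is the $\ell^2$ norm or the operator norm, and $B_L=\{x\in\mathbb Z^d:|x|\le L\}$.

### 1.4. Organization

Section 2 collects the algebraic identities and two general inequalities. In Section 3 we prove the main results, assuming Propositions 3.1 and 3.2. Those key propositions are proved in Section 4.

## 2. Preliminaries

The identities in Sections 2.1 and 2.2 hold for any symmetric kernel of total mass at most one.

### 2.1. Partition functions

For finite $\Lambda\subset\mathbb Z^d$ and variables $(\lambda_x)_{x\in\Lambda}$, let
$$Z_\Lambda=\sum_{\mathcal M}\prod_{\{x,y\}\in\mathcal M}\big(-D(x-y)\big)\prod_{x\in\Lambda\text{ not covered by }\mathcal M}\lambda_x,$$
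where $\mathcal M$ runs over sets of disjoint dimers in $\Lambda$. Writing $\partial_x=\partial/\partial\lambda_x$, we have $\partial_xZ_\Lambda=Z_{\Lambda\setminus x}$ and
$$Z_\Lambda=\lambda_xZ_{\Lambda\setminus x}-\sum_{y\in\Lambda\setminus x}D(x-y)Z_{\Lambda\setminus\{x,y\}}.\tag{2.1}$$

We use two classical theorems.

- (Heilmann and Lieb [15].) $Z_\Lambda\ne0$ if $\operatorname{Im}\lambda_x>0$ for every $x\in\Lambda$.
- (The inversion formula for heaps of pieces [21].) As formal series,
$$\frac{Z_{\Lambda\setminus x}}{Z_\Lambda}=\sum_{A\text{ in }\Lambda\text{ rooted at }x}D(A)\prod_y\lambda_y^{-N_y(A)}.\tag{2.2}$$

Define
$$g^\Lambda_x=\partial_x\log Z_\Lambda,\qquad G^\Lambda_{xy}=-\partial_x\partial_y\log Z_\Lambda,\qquad\Gamma^\Lambda_{xyv}=\partial_x\partial_y\partial_v\log Z_\Lambda,$$
evaluated with all variables equal to $\lambda$. By (2.2), these are series in $1/\lambda$ whose coefficients are nonnegative and increasing in $\Lambda$. We define them for infinite $\Lambda$ by monotone limits, omit $\Lambda$ when it is $\mathbb Z^d$, and set $g_x^\Lambda=0$ for $x\notin\Lambda$. With $g=g_o$ and $N_S=\sum_{x\in S}N_x$,
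$$g=\sum_na_n\lambda^{-2n-1},\qquad G_{ox}=\sum_n\varphi_n(x)\lambda^{-2n-2},$$
$$\sum_{x,y\in S}\Gamma_{oxy}=\sum_AD(A)N_S(A)\big(N_S(A)+1\big)\lambda^{-2|A|-3}.\tag{2.3}$$
For $x\ne y$, differentiation gives $Z_{\Lambda\setminus\{x,y\}}/Z_\Lambda=g_x^\Lambda g_y^\Lambda-G^\Lambda_{xy}$. Also $G^\Lambda_{xx}=(g_x^\Lambda)^2$. Hence, for all $x,y\in\Lambda$,
$$g_y^\Lambda-g_y^{\Lambda\setminus x}=G^\Lambda_{xy}/g_x^\Lambda.\tag{2.4}$$

### 2.2. The tree of self-avoiding paths

The following construction is due to Godsil [12]. Let $\mathcal T$ be the set of self-avoiding paths $\omega=(\omega_0,\dots,\omega_k)$ with $\omega_0=o$ and $k\ge0$, and let $D(\omega)=\prod_iD(\omega_i-\omega_{i-1})$. Set $H(\omega,\omega')=\sqrt{D(e)}$ if one of the two paths is obtained from the other by appending a step $e$, and $H(\omega,\omega')=0$ otherwise. Then $H$ is the sum of a contraction and its adjoint, so $\|H\|\le2$.

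Let $u=(\lambda-H)^{-1}\mathbb 1_o$, where $o$ also denotes the trivial path. Then
$$u(\omega)=\sqrt{D(\omega)}\prod_{i=0}^kg_{\omega_i}^{\mathbb Z^d\setminus\{\omega_0,\dots,\omega_{i-1}\}},\qquad G_{ox}=\sum_{\omega:o\to x}u(\omega)^2.\tag{2.5}$$
Indeed, in finite volume, (2.1) says that $u(\omega)=\sqrt{D(\omega)}Z_{\Lambda\setminus\omega}/Z_\Lambda$ solves $\lambda_{\omega_k}u(\omega)-Hu(\omega)=\mathbb 1_o(\omega)$. Telescoping gives the first identity. Differentiating $u(o)=g_o^\Lambda$ in $\lambda_x$ gives the second. Both pass to the limit coefficient by coefficient.

Let $\rho$ be the spectral measure of $H$ at $o$, so that
$$g(\lambda)=\int\frac{\rho(\mathrm ds)}{\lambda-s}.$$
Since $\sum_xg_x^\Lambda=Z_\Lambda'/Z_\Lambda$, comparing moments shows that $\rho$ is the limiting distribution of the zeros of $Z_\Lambda$ along cubes. Since $\mathcal T$ is connected and $H$ has nonnegative entries, $\|H\|=\lambda_c$. The resolvent extends $g$ and $G_{ox}$ analytically off $[-\lambda_c,\lambda_c]$.

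Write $u_\delta$ for $u$ at $\lambda=\lambda_c+\delta$, and $W_\delta=u_\delta^2$. Then
$$\chi(\delta)=-g'(\lambda_c+\delta)=\|u_\delta\|^2=\int\frac{\rho(\mathrm ds)}{(\lambda_c+\delta-s)^2}.\tag{2.6}$$
In particular, $\chi$ is decreasing, $\delta^2\chi(\delta)$ is nondecreasing, and $-\chi'(\delta)\le2\chi(\delta)/\delta$.

Suppose that $\omega$ consists of $\omega'$, a step $e$, and a translate of $\omega''$. Then (2.5) and monotonicity in $\Lambda$ give
$$W_\delta(\omega)\le W_\delta(\omega')D(e)W_\delta(\omega'').\tag{2.7}$$

### 2.3. Two inequalities

The first is a mean-field bound, proved in the manner of Aizenman and Newman [1].

**Lemma 2.1.** *For all $d$ and $\alpha$, we have $\chi(\delta)\ge c\,\delta^{-1/2}$ for $\delta\in(0,1]$.*

*Proof.* Let $\lambda_\Lambda$ be the largest zero of $Z_\Lambda$. For $\lambda>\lambda_\Lambda$, the series for $\Lambda$ and its subsets converge. We have $\lambda_\Lambda\le\lambda_c$, because $Z_\Lambda$ is a product of reciprocals of such series. Moreover $\lambda_\Lambda\to\lambda_c$ along cubes, because the distribution of zeros converges to $\rho$.

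Let $\bar\chi(\lambda)=\max_x\sum_yG^\Lambda_{xy}$. It is at least $|\Lambda|^{-1}(\lambda-\lambda_\Lambda)^{-2}$, so it diverges at $\lambda_\Lambda$.

For a $k$-step path, let $W(\omega)=D(\omega)(Z_{\Lambda\setminus\omega}/Z_\Lambda)^2$. Delete the vertices of $\omega$ one at a time, using (2.4) and $g_x^\Lambda\ge1/\lambda$. This gives
$$-\frac{\mathrm d}{\mathrm d\lambda}\log W(\omega)=2\sum_y\big(g_y^\Lambda-g_y^{\Lambda\setminus\omega}\big)\le2\lambda(k+1)\bar\chi.$$
By the finite-volume form of (2.7), the sum of $(k+1)W(\omega)$ over paths from any given site is at most $\bar\chi+\bar\chi^2$. Since $\bar\chi\ge\lambda^{-2}$, we obtain $-\bar\chi'\le C\bar\chi^3$ almost everywhere on $(\lambda_\Lambda,3]$. Integration yields $\bar\chi\ge c(\lambda-\lambda_\Lambda)^{-1/2}$. Finally, $\chi(\delta)\ge\bar\chi(\lambda_c+\delta)$, and we let $\Lambda\uparrow\mathbb Z^d$. ∎

The second is an instance of the self-concordance of hyperbolic polynomials [13].

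**Lemma 2.2.** *For $\lambda=\lambda_c+\delta$ and $L\ge1$,*
$$\sum_{x,y\in B_L}\Gamma_{oxy}\le CL^{d/2}\chi(\delta)^{3/2}.$$

*Proof.* Let $\Lambda\supset B_{2L}$ be finite, and set $\lambda_x=\lambda+s\mathbb 1_{\{x\in B_{2L}\}}$. By the Heilmann–Lieb and Hurwitz theorems, $Z_\Lambda$ has only real zeros $s_i$ as a polynomial in $s$. None of them is $0$. Differentiating $\log Z_\Lambda$ at $s=0$,
$$\sum_{x,y,v\in B_{2L}}\Gamma^\Lambda_{xyv}\le2\sum_i|s_i|^{-3}\le2\Big(\sum_is_i^{-2}\Big)^{3/2}=2\Big(\sum_{x,y\in B_{2L}}G^\Lambda_{xy}\Big)^{3/2}\le2\big(|B_{2L}|\chi(\delta)\big)^{3/2}.$$
Let $\Lambda\uparrow\mathbb Z^d$. By translation invariance, the left-hand side is then at least $|B_L|\sum_{x,y\in B_L}\Gamma_{oxy}$. ∎

## 3. Proof of the main results

We use the following two propositions, whose proofs are deferred to Section 4.

**Proposition 3.1.**

(i) *Let $d$ and $\alpha$ be arbitrary. If $\frac12<\beta<2$ and $\beta\ge2\alpha/(d+\alpha)$, then $\chi(\delta)\le C_\beta\,\delta^{-\beta}$ for all $\delta>0$.*

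(ii) *If $d=1$, then $\chi(\delta)\le C\delta^{-3/2}$ for all $\delta>0$.*

In cases (LR), (SR) and (B), this gives
$$\chi(\delta)\le C\delta^{-\gamma}\qquad[\delta>0].\tag{3.1}$$
For $\delta\in(0,1]$, let $\ell(\delta)=\delta^{-\nu}$ in cases (LR) and (SR), and $\ell(\delta)=\delta^{-\nu}\log(2/\delta)$ in case (B).

**Proposition 3.2.** *In cases (LR), (SR) and (B), for every $r\in(0,\alpha)$ and $\delta\in(0,1]$,*
$$\sum_x|x|^rG_{ox}(\lambda_c+\delta)\le C\chi(\delta)\,\ell(\delta)^r.$$

For $S\subset\mathbb Z^d$ we write $F_S=\sum_{x\in S}G_{ox}$ and $\varphi_n(S)=\sum_{x\in S}\varphi_n(x)$.

### 3.1. Proof of Theorem 1.1

We first bound $\chi$ from below. We have $-\chi'=\sum_{x,y}\Gamma_{oxy}$, and we split this sum according to whether both $x$ and $y$ lie in $B_L$. By Lemma 2.2 and the convexity of $F_{B_L^c}$ on $(\lambda_c,\infty)$,
$$-\chi'(\delta)\le CL^{d/2}\chi(\delta)^{3/2}+\frac4\delta F_{B_L^c}\Big(\lambda_c+\frac\delta2\Big).$$
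Take $L=R\,\ell(\delta)$. By Proposition 3.2 and $\chi(\delta/2)\le4\chi(\delta)$, the last term is at most $\chi(\delta)/(8\delta)$ if the constant $R$ is large enough. With $h(\delta)=\delta^2\ell(\delta)^d\chi(\delta)$, this gives
$$-\frac{\delta\chi'(\delta)}{\chi(\delta)}\le\frac18+Ch(\delta)^{1/2}.$$
Choose $c_0>0$ so that the right-hand side is at most $\frac14$ whenever $h(\delta)\le c_0$.

The function $\delta^2\ell(\delta)^d$ equals $\delta^\gamma$, times $\log^d(2/\delta)$ in case (B). Since $\gamma>\frac12$, there is a $\delta_*>0$ such that $h'>0$ at every $\delta\le\delta_*$ with $h(\delta)\le c_0$.

Suppose that $h(\delta_0)\le c_0$ for some $\delta_0\le\delta_*$. Then $h\le c_0$ on all of $(0,\delta_0]$, so $\chi(\delta)\le\chi(\delta_0)(\delta_0/\delta)^{1/4}$ there. This contradicts Lemma 2.1. Therefore
$$\chi(\delta)\ge c\,\delta^{-2}\ell(\delta)^{-d}\qquad[0<\delta\le1].\tag{3.2}$$
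Together with (3.1), this proves the claim about $\chi$.

Next, split the integral in (2.6) at $\lambda_c-\Delta$. For all $\delta,\Delta>0$ we obtain
$$\delta^2\big(\chi(\delta)-4\chi(\Delta)\big)\le\rho([\lambda_c-\Delta,\lambda_c])\le4\Delta^2\chi(\Delta).\tag{3.3}$$
The upper bound on $\rho$ follows from (3.1). For the lower bound, use (3.1) and (3.2) with $\delta=c\Delta$ for a small constant $c$. In case (B), use $\delta=c\Delta/\log^C(2/\Delta)$ instead. ∎

### 3.2. Proof of Theorem 1.2

Recall that $a_n=\int s^{2n}\rho(\mathrm ds)$ and that $\rho$ is symmetric. Restricting the integral to $[\lambda_c-\frac1{2n},\lambda_c]$ gives a lower bound. Summing over intervals of length $1/n$ gives an upper bound. By Theorem 1.1,
$$a_n\asymp\lambda_c^{2n}n^{-d\nu},\qquad\varphi_n(\mathbb Z^d)\asymp\lambda_c^{2n}n^{\gamma-1},\tag{3.4}$$
except that in case (B) the lower bounds lose a power of $\log(n+1)$.

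For the gyration radius we need a transfer lemma in the spirit of [11].

**Lemma 3.3.** *Assume (3.1), and let $k,n\ge1$, $\epsilon>0$ and $S\subset\mathbb Z^d$. If $|F_S^{(k)}(\lambda_c+\frac1n)|\le\epsilon\,n^{\gamma+k}$, then*
$$\varphi_n(S)\le C_k\,\epsilon^{1-1/(\gamma+k)}\lambda_c^{2n}n^{\gamma-1}.$$

*Proof.* Let $\lambda=(\lambda_c+\frac1n)e^{i\vartheta}$. Since $F_S$ is even, it suffices to consider $|\vartheta|\le\pi/2$. The coefficients of $F_S$ are nonnegative, so $|F_S^{(k)}(\lambda)|\le\epsilon n^{\gamma+k}$.

On the other hand, $|\lambda-s|\ge c(|\vartheta|+\lambda_c-s)$ on the support of $\rho$. By (2.5), the Leibniz rule and the Schwarz inequality,
$$|F_S^{(k)}(\lambda)|\le C_k\sum_{j=0}^k\|(\lambda-H)^{-j-1}\mathbb 1_o\|\,\|(\lambda-H)^{-(k-j)-1}\mathbb 1_o\|\le C_k|\vartheta|^{-k}\chi(|\vartheta|)\le C_k|\vartheta|^{-\gamma-k}.$$
Cauchy's formula for the coefficients of $F_S^{(k)}$ now yields
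$$n^k\varphi_n(S)\le C_k\lambda_c^{2n}\int_0^\infty\min\{\epsilon n^{\gamma+k},\vartheta^{-\gamma-k}\}\,\mathrm d\vartheta\le C_k\lambda_c^{2n}(\epsilon n^{\gamma+k})^{1-1/(\gamma+k)}.\qquad∎$$

*Upper bound.* Fix $r<r'<r''<\alpha$, and let $S=B_L^c$. By Cauchy's estimate, positivity of the coefficients and Proposition 3.2,
$$|F_S^{(k)}(\lambda_c+\tfrac1n)|\le C_kn^kF_S(\lambda_c+\tfrac1{2n})\le C_k\big(\ell(1/n)/L\big)^{r''}n^{\gamma+k}.$$
Choose $k$ so large that $r''(1-\frac1{\gamma+k})\ge r'$. Lemma 3.3 gives
$$\varphi_n(B_L^c)\le C\big(\ell(1/n)/L\big)^{r'}\lambda_c^{2n}n^{\gamma-1}\qquad[L\ge\ell(1/n)].$$
Integrating against $rL^{r-1}\mathrm dL$ and using (3.4), we obtain $\xi_n^{(r)}\le Cn^\nu$. In case (B) there is an additional logarithmic factor.

*Lower bound.* Let $S=B_L$ with $L\ge1$, and let $\lambda=\lambda_c+\frac1n$. By the Schwarz inequality and (2.3),
$$|F_S'(\lambda)|=\sum_AD(A)N_S(A)(2|A|+2)\lambda^{-2|A|-3}\le\Big(\sum_{x,y\in S}\Gamma_{oxy}\Big)^{1/2}\big(2g''(\lambda)\big)^{1/2}.$$
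We have $g''(\lambda)\le2n\chi(1/n)$. Lemma 2.2, (3.1) and $2-\gamma=d\nu$ therefore imply
$$|F_S'(\lambda)|\le CL^{d/4}n^{5\gamma/4+1/2}=C(L/n^\nu)^{d/4}\,n^{\gamma+1}.$$
Lemma 3.3 with $k=1$ gives $\varphi_n(B_L)\le C(L/n^\nu)^c\lambda_c^{2n}n^{\gamma-1}$.

Take $L$ to be a small constant multiple of $n^\nu$, divided by a suitable power of $\log(n+1)$ in case (B). Then (3.4) shows that $\varphi_n(B_L)\le\frac12\varphi_n(\mathbb Z^d)$ for large $n$. Hence $\xi_n^{(r)}\ge2^{-1/r}L$. The remaining finitely many $n$ affect only the constant. ∎

### 3.3. Proof of Theorem 1.3

If $d\ge3\alpha$, then $2\alpha/(d+\alpha)\le\frac12$. Lemma 2.1 and Proposition 3.1(i) give
$$c\,\delta^{-1/2}\le\chi(\delta)\le C_\epsilon\,\delta^{-1/2-\epsilon}$$
for every small $\epsilon>0$. Using (3.3) with $\delta=c_\epsilon\Delta^{1+2\epsilon}$, we obtain $\rho([\lambda_c-\Delta,\lambda_c])=\Delta^{3/2+o(1)}$. The claim follows as in (3.4). ∎

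Corollary 1.4 is immediate from Theorems 1.2 and 1.3.

## 4. Proof of the key propositions

Since $\chi(\delta)\le\delta^{-2}$, it suffices to prove Proposition 3.1 for $\delta\le1$.

### 4.1. Proof of Proposition 3.1(i)

The first lemma is an approximate form of the subordination equation for free convolution with a semicircle law [2]. Its proof uses the method of characteristics familiar from Dyson Brownian motion (see, e.g., [16]).

**Lemma 4.1.** *Let $K$ be a finitely supported symmetric probability distribution with $K(o)=0$ and $K\le\kappa$. Let $t>0$ satisfy $tK\le D/2$, and let $\tilde g$ be the function $g$ for the kernel $D-tK$. If $\operatorname{Im}\lambda=\eta>0$, then there is a $\zeta$ with $\operatorname{Im}\zeta\ge\eta$ such that*
$$|\tilde g(\zeta)-g(\lambda)|\le\frac\kappa\eta,\qquad|\zeta-\lambda+tg(\lambda)|\le\frac{t\kappa}\eta.$$

*Proof.* For $s\in[0,t]$, let $g_s$ and $H_s$ correspond to the kernel $D-(t-s)K$. Let $b_s=\sum_xK(x)G_{ox}$, computed for the same kernel. We claim that
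$$\partial_sg_s=-g_sg_s'+\tfrac12b_s',\tag{4.1}$$
where primes denote derivatives in $\lambda$.

The derivative of $Z_\Lambda$ in the weight of the dimer $\{x,y\}$ is $-Z_{\Lambda\setminus\{x,y\}}$. On a torus with $V$ sites, this gives
$$\partial_s(V^{-1}\log Z)=-\tfrac12(g_s^2-b_s).$$
Differentiating in $\lambda$ gives (4.1) on the torus. For a finitely supported kernel, each coefficient of the series in $1/\lambda$ on $\mathbb Z^d$ agrees with that on a large torus. Monotone convergence of the coefficients extends the $s$-integrated form of (4.1) to general kernels, for $|\lambda|>2$. Since $H_s$ is norm-continuous in $s$, analytic continuation proves (4.1) in the upper half-plane.

By (2.5) and the Schwarz inequality,
$$\tfrac12|b_s'(\lambda)|\le\kappa\|(\lambda-H_s)^{-1}\mathbb 1_o\|\,\|(\lambda-H_s)^{-2}\mathbb 1_o\|\le\kappa\frac{|\operatorname{Im}g_s(\lambda)|}{(\operatorname{Im}\lambda)^2}.$$

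Solve $\dot z(s)=g_s(z(s))$ backward from $z(t)=\lambda$. Since $\operatorname{Im}g_s<0$, the solution stays in $\{\operatorname{Im}z\ge\eta\}$ and exists down to $s=0$. By (4.1),
$$\Big|\frac{\mathrm d}{\mathrm ds}g_s(z(s))\Big|\le\kappa\frac{|\operatorname{Im}g_s(z(s))|}{(\operatorname{Im}z(s))^2}=\kappa\frac{\mathrm d}{\mathrm ds}\frac1{\operatorname{Im}z(s)}.$$
Hence $|g_s(z(s))-g(\lambda)|\le\kappa/\eta$ for all $s\in[0,t]$. Take $\zeta=z(0)$, and integrate $\dot z$ to get the second bound. ∎

Let $\beta_0=2\alpha/(d+\alpha)$. In the next lemma the constant 2 is essential: it is the value of $\int_0^\delta\chi\big/(\delta\chi(\delta))$ when $\chi(\delta)=\delta^{-1/2}$.

**Lemma 4.2.** *For every $\epsilon\in(0,\frac13)$ there is a $C_\epsilon$ such that, for $\delta\in(0,1]$,*
$$(1-2\epsilon)\int_{\epsilon\delta}^\delta\chi(v)\,\mathrm dv\le2\delta\chi(\delta)+C_\epsilon\delta^{1-\beta_0}.$$

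*Proof.* Let $K$ be uniform on $B_R\setminus\{o\}$. By (1.1), Lemma 4.1 applies with $t=cR^{-\alpha}$ and $\kappa=CR^{-d}$. Set $\eta=\epsilon^2\delta$. Take $R$ to be a large, $\epsilon$-dependent multiple of $\delta^{-2/(d+\alpha)}$, so that
$$t\kappa\le\tfrac12\epsilon\eta^2,\qquad t\ge c_\epsilon\delta^{\beta_0}.$$

Apply Lemma 4.1 at the two points
$$\lambda_1=\lambda_c+\epsilon\delta+i\eta,\qquad\lambda_2=\lambda_c+\delta+i\eta.$$
This gives $\zeta_1$ and $\zeta_2$. With $w_j=\zeta_j+t\tilde g(\zeta_j)$, we have
$$|\zeta_j-\lambda_j+tg(\lambda_j)|\le\tfrac12\epsilon\eta,\qquad|w_j-\lambda_j|\le\epsilon\eta.\tag{4.2}$$

Let $\tilde\rho$ be the spectral measure of $\tilde g$, and let $f_j(s)=(\zeta_j-s)^{-1}$. Then
$$\frac{w_j-\overline{w_k}}{\zeta_j-\overline{\zeta_k}}=1-t\int f_j\overline{f_k}\,\mathrm d\tilde\rho.$$
The inequality $\int|f_1-f_2|^2\mathrm d\tilde\rho\ge0$ therefore reads
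$$\frac{\operatorname{Im}w_1}{\operatorname{Im}\zeta_1}+\frac{\operatorname{Im}w_2}{\operatorname{Im}\zeta_2}\le2\operatorname{Re}\frac{w_1-\overline{w_2}}{\zeta_1-\overline{\zeta_2}}.\tag{4.3}$$

By (4.2) and $|\operatorname{Im}g(\lambda_2)|\le\eta\chi(\delta)$,
$$\operatorname{Im}w_j\ge(1-\epsilon)\eta,\qquad\operatorname{Im}\zeta_2\le\eta\big(2+t\chi(\delta)\big),\qquad|w_1-\overline{w_2}|\le\delta.$$
Dropping the first term in (4.3), which is positive, we obtain
$$|\zeta_1-\overline{\zeta_2}|\le\frac{2\delta}{1-\epsilon}\big(2+t\chi(\delta)\big).\tag{4.4}$$

For $v\ge\epsilon\delta$ we have $\eta/v\le\epsilon$, and hence
$$-\frac{\mathrm d}{\mathrm dv}\operatorname{Re}\frac1{v+i\eta}=\frac{v^2-\eta^2}{(v^2+\eta^2)^2}\ge\frac{1-3\epsilon^2}{v^2}.$$
Using (4.2) again, together with (2.6),
$$\operatorname{Re}(\zeta_2-\zeta_1)\ge t\operatorname{Re}\big(g(\lambda_1)-g(\lambda_2)\big)\ge t(1-3\epsilon^2)\int_{\epsilon\delta}^\delta\chi(v)\,\mathrm dv.$$
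Compare this with (4.4), divide by $t$, and use $(1-\epsilon)(1-3\epsilon^2)\ge1-2\epsilon$. ∎

We now complete the proof of Proposition 3.1(i). Since $\beta>\frac12$, we can fix $\epsilon$ so that
$$q:=(1-2\epsilon)\int_\epsilon^1v^{-\beta}\,\mathrm dv-2>0.$$
Let $f(\delta)=\delta^\beta\chi(\delta)$. Since $\beta\ge\beta_0$, Lemma 4.2 shows that
$$f\ge f(\delta)\ \text{ on }[\epsilon\delta,\delta]\quad\Longrightarrow\quad f(\delta)\le C_\epsilon/q.\tag{4.5}$$

Suppose that $f$ is unbounded on $(0,1]$. Fix $m>\max\{f(1),C_\epsilon/q\}$, and choose $\delta_0$ with $f(\delta_0)>\epsilon^{-2}m$. Let $\delta$ be the smallest point of $[\delta_0,1]$ at which $f=m$. Since $v^2\chi(v)$ is nondecreasing, $f(\delta_0)\le(\delta/\delta_0)^2m$. Thus $\delta_0<\epsilon\delta$, and $f\ge m=f(\delta)$ on $[\epsilon\delta,\delta]$. This contradicts (4.5). ∎

### 4.2. Proof of Proposition 3.1(ii)

Let $\lambda=\lambda_c+\delta$ and $m(x,y)=g_y^{\mathbb Z\setminus x}$. By (2.4),
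$$G_{xy}=g\big(g-m(x,y)\big).\tag{4.6}$$

We claim that $m$ satisfies the triangle inequality. Let $x,y,v$ be distinct. For $\Lambda\ni y,v$, the identities (2.4) and (2.5) give
$$g_v^\Lambda-g_v^{\Lambda\setminus y}=g_y^\Lambda\cdot\frac{G^\Lambda_{yv}}{(g_y^\Lambda)^2}.$$
The last ratio increases with $\Lambda$, because the denominator cancels the factor $i=0$ in (2.5). It is therefore at most $G_{yv}/g^2\le1$. Taking $\Lambda=\mathbb Z\setminus x$, we get
$$m(x,v)\le g_v^{\mathbb Z\setminus\{x,y\}}+m(x,y)\le m(y,v)+m(x,y).$$

Next, (2.1) gives $1/g=\lambda-\sum_yD(y)m(o,y)$. Hence $m(o,\pm1)\le\lambda/D(1)$, and the triangle inequality yields $m(o,x)\le C|x|$.

By (4.6), $G_{ox}\ge g^2/2$ for $|x|\le cg$. Thus $\chi\ge cg^3$, which means that $(g^{-2})'\ge c$. It follows that $g(\lambda_c+\delta)\le C\delta^{-1/2}$. Finally, (2.6) gives $\chi(\delta)\le g(\lambda_c+\delta)/\delta$. ∎

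### 4.3. Proof of Proposition 3.2

Let $\mathbb E_\delta$ denote expectation under the probability measure $W_\delta/\chi(\delta)$ on $\mathcal T$. By (2.5), we must bound the $r$th moment of the endpoint of the path.

The main tool compares the path weights at two distances from criticality. It is a Combes–Thomas estimate [7] in which the weight function is itself a ratio of resolvents. A related square-root phenomenon, for the depth of a tree recursion, appears in [14].

**Lemma 4.3.** *Let $j\in\mathbb Z_+$, $\Delta=4^j\delta$ and $\Phi=\log(u_\delta/u_\Delta)\ge0$. With $b=2^{-j}/3$,*
$$\|e^{b\Phi}u_\delta\|\le49\,\|u_\delta\|.$$

*Proof.* For $\phi:\mathcal T\to\mathbb R$, let $H[\phi]$ be the symmetric matrix with entries $H(\omega,\omega')\cosh(\phi(\omega)-\phi(\omega'))$.

*Step 1: a bound on $H[\Phi/2]$.* For adjacent $\omega,\omega'$, set
$$Q(\omega,\omega')=\frac12\bigg(\frac{u_\delta(\omega')}{u_\delta(\omega)}+\frac{u_\Delta(\omega')}{u_\Delta(\omega)}\bigg).$$
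Then $Q(\omega,\omega')Q(\omega',\omega)=\cosh^2\frac{\Phi(\omega)-\Phi(\omega')}2$. Also $Hu_z\le(\lambda_c+z)u_z$ pointwise, for $z=\delta,\Delta$. By the arithmetic–geometric mean inequality, every finitely supported real $\psi$ satisfies
$$|\langle\psi,H[\Phi/2]\psi\rangle|\le\sum_\omega\psi(\omega)^2\sum_{\omega'}H(\omega,\omega')Q(\omega,\omega')\le(\lambda_c+\Delta)\|\psi\|^2.$$
Thus $\|H[\Phi/2]\|\le\lambda_c+\Delta$.

*Step 2: a weighted resolvent bound.* For $0\le p\le\frac12$, comparing Taylor series gives
$$\cosh(pv)\le1-4p^2+4p^2\cosh(v/2).$$
Hence $\|H[p\Phi]\|\le\lambda_c+4p^2\Delta$. The same bound holds for $\phi=p(\Phi\wedge N)$, for any $N>0$, since truncation does not increase the differences of $\Phi$.

Let $z>4p^2\Delta$, let $f\in\ell^2(\mathcal T)$ be real, and put $\psi=e^\phi(\lambda_c+z-H)^{-1}f$. The symmetric part of $e^\phi He^{-\phi}$ is $H[\phi]$, so
$$\langle\psi,e^\phi f\rangle=\langle\psi,(\lambda_c+z-H[\phi])\psi\rangle\ge(z-4p^2\Delta)\|\psi\|^2.$$
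Letting $N\to\infty$, we obtain
$$\|e^{p\Phi}(\lambda_c+z-H)^{-1}f\|\le\frac{\|e^{p\Phi}f\|}{z-4p^2\Delta}.\tag{4.7}$$

*Step 3: iteration.* For $0\le i\le j$, let
$$z_i=4^i\delta,\qquad p_i=2^ib,\qquad Y_i=\frac{\|e^{p_i\Phi}u_{z_i}\|}{\|u_\delta\|}.$$
Note that $p_i\le\frac13$ and $4p_i^2\Delta=\frac49z_i$. The resolvent identity gives
$$u_{z_i}=u_{z_{i+1}}+3z_i(\lambda_c+z_i-H)^{-1}u_{z_{i+1}}.$$
By (4.7) and then the Schwarz inequality,
$$\|e^{p_i\Phi}u_{z_i}\|\le7\|e^{p_i\Phi}u_{z_{i+1}}\|\le7\|e^{p_{i+1}\Phi}u_{z_{i+1}}\|^{1/2}\|u_{z_{i+1}}\|^{1/2}.$$
Since $\|u_{z_{i+1}}\|\le\|u_\delta\|$, this shows that $Y_i\le7Y_{i+1}^{1/2}$. Finally, $Y_j\le1$, because $e^{p_j\Phi}u_\Delta\le u_\delta$ pointwise. Backward induction gives $Y_0\le49$. ∎

For $S\subset\mathbb Z^d$, let $M_S(\omega)$ be the number of steps of $\omega$ whose displacement lies in $S$, and let $D(S)=\sum_{e\in S}D(e)$.

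**Lemma 4.4.** *Let $\Delta=4^j\delta$ with $j\in\mathbb Z_+$, and suppose that $D(S)\chi(\Delta)\le\frac12$. Then*
$$\sum_\omega W_\Delta(\omega)2^{M_S(\omega)}\le2\chi(\Delta),\tag{4.8}$$
*and $\mathbb E_\delta[M_S^q]^{1/q}\le C_q\sqrt{\Delta/\delta}$ for every $q\ge1$.*

*Proof.* Cutting a path at $k$ marked steps and using (2.7), we get
$$\sum_\omega W_\Delta(\omega)\binom{M_S(\omega)}k\le\chi(\Delta)^{k+1}D(S)^k.$$
Summing over $k$ gives (4.8).

Let $b$ and $\Phi$ be as in Lemma 4.3, and put $a=b/(1+b)\ge2^{-j}/4$. Since $W_\Delta=W_\delta e^{-2\Phi}$ and $b(1-a)=a$,
$$W_\delta2^{aM_S}=\big(W_\Delta2^{M_S}\big)^a\big(W_\delta e^{2b\Phi}\big)^{1-a}.$$
Hölder's inequality, (4.8), Lemma 4.3 and $\chi(\Delta)\le\chi(\delta)$ give $\mathbb E_\delta[2^{aM_S}]\le49^2$. The moment bound follows. ∎

We now complete the proof of Proposition 3.2. By (1.1) and (3.1), we can choose a power of two $L\asymp\delta^{-\gamma/\alpha}$ such that $S_\infty=\{e:|e|\ge L\}$ satisfies $D(S_\infty)\chi(\delta)\le\frac12$. In each of the three cases, $L\le C\ell(\delta)$. The distance traveled by a path is at most $X_1+X_2$, where $X_1$ is the total length of its steps shorter than $L$, and $X_2$ is the total length of the others.

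*Short steps.* For $1\le2^i<L$, let $S_i=\{e:2^i\le|e|<2^{i+1}\}$, so that $D(S_i)\le C2^{-i\alpha}$. By (3.1), the hypothesis of Lemma 4.4 holds for some $\Delta=4^j\delta$ with $\Delta\le C2^{-i\alpha/\gamma}$. Here we use that $\delta\le C2^{-i\alpha/\gamma}$ when $2^i<L$.

With $q=r\vee1$, Minkowski's inequality gives
$$\mathbb E_\delta[X_1^q]^{1/q}\le C\delta^{-1/2}\sum_{2^i<L}2^{i(1-\alpha/(2\gamma))}\le C\times\begin{cases}\delta^{-\gamma/\alpha},&\alpha<2\gamma,\\\delta^{-1/2}\log(2/\delta),&\alpha=2\gamma,\\\delta^{-1/2},&\alpha>2\gamma.\end{cases}$$
By (1.2), the three lines correspond to (LR), (B) and (SR), respectively. In case (LR), $\gamma/\alpha=\nu$. In each case the right-hand side is therefore $C\ell(\delta)$.

*Long steps.* Let $M=M_{S_\infty}$. Summing over the long steps $e$ of the path,
$$X_2^r\le M^r\sum_e|e|^r\le C\,2^{M-1}\sum_e|e|^r.$$
Cut the path at $e$ using (2.7), and apply (4.8) with $j=0$ to both pieces. Since $r<\alpha$ and $\chi(\delta)\le CL^\alpha$,
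$$\mathbb E_\delta[X_2^r]\le C\chi(\delta)\sum_{|e|\ge L}|e|^rD(e)\le C\chi(\delta)L^{r-\alpha}\le CL^r.$$

Combining the two bounds gives $\mathbb E_\delta[(X_1+X_2)^r]\le C\ell(\delta)^r$. This completes the proof of Proposition 3.2, and hence of Theorems 1.1–1.3. ∎

## References

1. M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* **36** (1984) 107–143.
2. P. Biane. On the free convolution with a semi-circular distribution. *Indiana Univ. Math. J.* **46** (1997) 705–718.
3. M. Bousquet-Mélou and A. Rechnitzer. Lattice animals and heaps of dimers. *Discrete Math.* **258** (2002) 235–274.
4. D. C. Brydges and J. Z. Imbrie. Branched polymers and dimensional reduction. *Ann. of Math.* **158** (2003) 1019–1039.
5. J. L. Cardy. Directed lattice animals and the Lee–Yang edge singularity. *J. Phys. A* **15** (1982) L593–L595.
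6. L.-C. Chen and A. Sakai. Asymptotic behavior of the gyration radius for long-range self-avoiding walk and long-range oriented percolation. *Ann. Probab.* **39** (2011) 507–548.
7. J. M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* **34** (1973) 251–270.
8. D. Dhar. Exact solution of a directed-site animals-enumeration problem in three dimensions. *Phys. Rev. Lett.* **51** (1983) 853–856.
9. M. E. Fisher. Yang–Lee edge singularity and $\phi^3$ field theory. *Phys. Rev. Lett.* **40** (1978) 1610–1613.
10. M. E. Fisher, S.-K. Ma and B. G. Nickel. Critical exponents for long-range interactions. *Phys. Rev. Lett.* **29** (1972) 917–920.
11. P. Flajolet and A. Odlyzko. Singularity analysis of generating functions. *SIAM J. Discrete Math.* **3** (1990) 216–240.
12. C. D. Godsil. Matchings and walks in graphs. *J. Graph Theory* **5** (1981) 285–297.
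13. O. Güler. Hyperbolic polynomials and interior point methods for convex programming. *Math. Oper. Res.* **22** (1997) 350–377.
14. N. J. A. Harvey, P. Srivastava and J. Vondrák. Computing the independence polynomial: from the tree threshold down to the roots. In *Proc. 29th ACM–SIAM Symposium on Discrete Algorithms* (2018).
15. O. J. Heilmann and E. H. Lieb. Theory of monomer-dimer systems. *Comm. Math. Phys.* **25** (1972) 190–232.
16. J. Huang and B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. *Probab. Theory Related Fields* **175** (2019) 209–253.
17. T. Hutchcroft. Critical long-range percolation I–III. arXiv:2508.18807, 2508.18808, 2508.18809 (2025).
18. Z. Li, K. Chen, Z. Fan and Y. Deng. The $6-\epsilon$ expansion for long-range Lee–Yang and percolation criticality. arXiv:2608.15120 (2026).
19. J. Sak. Recursion relations and fixed points for ferromagnets with long-range interactions. *Phys. Rev. B* **8** (1973) 281–285.
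20. G. Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. *Comm. Math. Phys.* **358** (2018) 343–436.
21. G. X. Viennot. Heaps of pieces, I: Basic definitions and combinatorial lemmas. In *Combinatoire énumérative*, Lecture Notes in Math. **1234** (Springer, 1986) 321–350.
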